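\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\il}{\ensuremath{\mathbf{IL}}}
\newcommand{\ext}[1]{\ensuremath{\mathbf{IL}\mathsf{#1}}}
\newcommand{\ilx}{\ext{X}}
\newcommand{\ilal}{\ensuremath{\mathbf{IL}(\mathrm{All})}}
\newcommand{\gj}{\ensuremath{\mathbf{GJ}}}
\newcommand{\sot}{\ensuremath{\mathsf{S}^1_2}}
\newcommand{\isig}{\ensuremath{\mathrm{I}\Sigma_1}}
\newcommand{\tr}{\mathcal{T}}
\newcommand{\XT}{\mathsf{X}_{\tr}}
\newcommand{\ax}{\mathfrak{s}}
\newcommand{\wk}{\blacktriangleright}
\newcommand{\rs}{\rightsquigarrow}

\title{An Axiomatization of the Interpretability Logic\\
of all Reasonable Arithmetical Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

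\begin{document}
\maketitle

\begin{abstract}
The laws of interpretability that a theory can prove vary with the theory.
Those provable in every theory with a little arithmetic form the logic \ilal.
In this paper we determine that logic. It is axiomatized over \il\ by an
explicit family of principles indexed by finite trees, and it is complete for
a simple class of finite frames. It is PSPACE-complete. We compute its frame
conditions and deduce that it is not finitely axiomatizable, even over the
two infinite series of principles of Goris and Joosten.

On the arithmetical side, the new principles are verified in \sot\ by means of
definable cuts. Conversely, every sound extension of \isig\ has a presentation
whose interpretability logic is exactly \ilal.
\end{abstract}

\section{Introduction}

Interpretations are a basic means of comparing theories. A theory that can code
syntax can reason about interpretations between its own finite extensions, and
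the propositional laws that it proves about them form its interpretability
logic. For Peano Arithmetic this logic is \ext{M} \cite{Ber,Sha}. For sound,
sufficiently strong, finitely axiomatized theories it is \ext{P} \cite{Vis90}.
The laws shared by all reasonable arithmetical theories form the logic \ilal,
and it is an old problem of Visser to say what they are.

The successive candidates were \ext{W} \cite{Vis88}, \ext{W^*} \cite{Vis91} and
\ext{P_0W^*} \cite{JV}. Goris and Joosten \cite{GJ11} refuted the last of these
by proving that
\[
\mathsf{R}:\quad A\rhd B\to\neg(A\rhd\neg C)\rhd B\wedge\Box C
\]
belongs to \ilal\ and is not derivable in \ext{P_0W^*}. They later extended
$\mathsf R$ to two infinite series of valid principles \cite{GJ20}. Mikec
\cite{Mik} studied a further series, which generalizes $\mathsf W$, and Joosten,
Mikec and Visser \cite{JMV} developed a calculus for soundness proofs. From
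above, it is known that \ilal\ is strictly smaller than $\ext{M}\cap\ext{P}$
\cite{Vis98}.

In this paper we solve the problem. We attach a principle $\XT$ to every finite
tree $\tr$, and prove that \ilal\ is the logic \ilx\ that these principles
axiomatize over \il\ (Theorem~\ref{thm:main}). The logic is decidable, and no
finite list of schemes axiomatizes it. One short member is
\begin{equation}\label{eq:short}
A\rhd\Diamond B\to\Box(B\rhd A\to\Box\neg B),
\end{equation}
which already does not follow from $\mathsf W$ and the two series of \cite{GJ20}.

As in \cite{JV,JMV}, a theory comes with a formula that presents its axioms, and
our counterexamples make use of this. The answer does not depend on how much
strength one demands of a reasonable theory: every sound extension of \isig, for
instance Peano Arithmetic, has a presentation whose logic is exactly \ilal\
(Theorem~\ref{thm:single}).

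In Section~\ref{sec:modal} we introduce the principles and prove that \ilx\ is
complete for what we call layered frames. In Section~\ref{sec:frames} we compute
frame conditions and compare \ilx\ with the earlier lower bound. Arithmetical
soundness is proved in Section~\ref{sec:sound}. To conclude,
Section~\ref{sec:complete} turns layered countermodels into arithmetical ones,
by a reduction to Visser's completeness theorem for \ext{P}.

\section{Preliminaries}

\subsection{Arithmetic and an upper bound}

A \emph{theory} is given by a $\Delta^b_1$ formula that defines its axioms, which
are sentences in the language of arithmetic. We call this formula its
\emph{presentation}. A theory is \emph{reasonable} if it proves Buss's finitely
axiomatizable theory \sot. This is the convention of \cite{GJ20}. The core theory
$\mathrm I\Delta_0+\Omega_1$ of \cite{GJ11} yields the same logic, since our
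counterexamples contain \isig. A theory is \emph{sound} if its axioms are true.

We write $\psi^j$ for the image of $\psi$ under a relative translation $j$, and
$\Box_T$ for provability in $T$. Interpretability is formalized as in \cite{GJ20,JMV}:
\[
j:\alpha\rhd_T\beta\quad\text{means}\quad
\forall\psi\,(\Box_{T+\beta}\psi\to\Box_{T+\alpha}\psi^j),
\]
and $\alpha\rhd_T\beta$ says that there is such a $j$.

Modal formulas are built from variables with the connectives, $\Box$ and $\rhd$.
The symbol $\rhd$ binds more weakly than $\wedge$ and $\vee$ and more strongly
than $\to$. A \emph{realization} $*$ assigns arithmetical sentences to the
variables. It extends to all formulas \emph{over $T$} by reading $\Box$ and $\rhd$
as $\Box_T$ and $\rhd_T$.

\begin{definition}
$\il(T)$ is the set of formulas $\varphi$ such that $T\vdash\varphi^*$ for all
realizations $*$ over $T$. The logic \ilal\ is the intersection of the $\il(T)$
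for reasonable $T$.
\end{definition}

We need one of the classical completeness theorems. The logic \ext{P} is defined below.

\begin{theorem}[Visser \cite{Vis90}; see also Zambella \cite{Zam}]\label{thm:visser}
Let $V$ be a sound extension of \isig, presented by a finite list of axioms. If
$\ext{P}\nvdash A$, there is a realization $\sharp$ over $V$ with $V\nvdash A^\sharp$.
\end{theorem}

The proof builds $\sharp$ from a finite countermodel by the diagonal lemma, so
$\sharp$ is computable from $A$ and $V$. Only Theorem~\ref{thm:single} depends on
this effectiveness.

\subsection{Lower bounds}

The logic \il\ has Modus Ponens and Necessitation as rules. Its axioms are those
of the provability logic $\mathbf{GL}$ and
\[
\begin{array}{ll@{\qquad}ll}
\mathsf{J1}&\Box(A\to B)\to A\rhd B&
\mathsf{J4}&A\rhd B\to(\Diamond A\to\Diamond B)\\
\mathsf{J2}&(A\rhd B)\wedge(B\rhd C)\to A\rhd C&
\mathsf{J5}&\Diamond A\rhd A\\
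\mathsf{J3}&(A\rhd C)\wedge(B\rhd C)\to A\vee B\rhd C.
\end{array}
\]
It proves $\Box A\leftrightarrow\neg A\rhd\bot$. For reasonable $T$, all
realizations of its axioms are provable in \sot\ \cite{Vis91,JMV}. Extensions are
named after the added schemes, such as
\[
\mathsf P:\ A\rhd B\to\Box(A\rhd B),\qquad
\mathsf W:\ A\rhd B\to A\rhd B\wedge\Box\neg A.
\]
Let \gj\ be the extension of \il\ by $\mathsf W$ and the \emph{slim} and
\emph{broad} series of \cite{GJ20}. Both series begin with $\mathsf R$. We shall
need only their frame conditions.

\subsection{Semantics}

A \emph{Veltman frame} consists of a nonempty set $W$, a transitive and
conversely well-founded relation $R$, and for each $x$ a preorder $S_x$ on
$\{y\mid xRy\}$ such that $xRyRz$ implies $yS_xz$. In a model on such a frame,
$\Box$ is interpreted by $R$, and
\[
x\Vdash A\rhd B\iff\forall u\,\bigl(xRu\Vdash A\Rightarrow\exists v\ uS_xv\Vdash B\bigr).
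\]
The logic \il\ is sound for Veltman frames, and $\mathsf P$ is valid if $xRyRzS_xu$
implies $zS_yu$.

By \cite{GJ20}, the slim series is valid on a frame if $wRxRyS_wz$ implies
$\mathcal G_n(x,y,z)$ for all $n$, where
\begin{align*}
\mathcal G_0(x,y,z)&:=\forall u\,(zRu\Rightarrow yS_xu),\\
\mathcal G_{n+1}(x,y,z)&:=\forall u\,\bigl(zRu\Rightarrow yS_xu\wedge
 \forall v\,(uS_xv\Rightarrow\mathcal G_n(z,u,v))\bigr).
\end{align*}
The broad series is valid if, for all $n\ge1$,
\[
x_nR\cdots Rx_1Rx_0Ry_0S_{x_1}y_1S_{x_2}\cdots S_{x_n}y_nRu\ \Rightarrow\ y_0S_{x_0}u.
\]

\section{Layered semantics and the logic \ilx}\label{sec:modal}

\subsection{The principles}

Let $\tr$ be a finite tree with root $o$. We write $b\sqsubseteq c$ if $b$ lies on
the path from $o$ to $c$, and $|c|$ for the number of nodes on that path. So
$|o|=1$. The \emph{height} of $\tr$ is the largest $|c|$.

\begin{definition}\label{def:X}
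For each node $c$, with $|c|=n$, take distinct variables $B_c,E_c^1,\dots,E_c^n$,
and write $A_c$ for $E_c^n$. Put
\begin{align*}
H_c&:=\bigwedge_{d\sqsupseteq c}\bigl(E_d^{n}\rhd E_d^{n-1}\vee B_c\bigr),\\
X_c&:=H_c\to A_c\rhd B_c,\\
E_c^0&:=\bigvee_{b\sqsubseteq c}\Diamond A_b\ \vee\bigvee_{e\text{ a child of }c}\neg X_e.
\end{align*}
The principle $\XT$ is the scheme $X_o$. The logic \ilx\ extends \il\ by all $\XT$.
\end{definition}

There is no circularity. For $c\ne o$ the formula $X_c$ is built directly from
the variables. This determines all $E_c^0$, and then $X_o$.

The one-point tree gives $A\rhd\Diamond A\vee B\to A\rhd B$, which is equivalent
to $\mathsf W$ as a scheme. Nested generalizations of $\mathsf W$ of a related
shape occur in \cite{Mik}. For the tree with two nodes $o,d$, substituting
$\neg X_d$ for $A_o$ yields
\[
E^1_d\rhd\Diamond A_d\vee B_o\ \to\
\neg\bigl(A_d\rhd E^1_d\vee B_d\to A_d\rhd B_d\bigr)\rhd B_o.
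\]
From this we obtain $\mathsf R$ by taking
$(E^1_d,A_d,B_d,B_o)=(A,\,A\vee\neg C,\,\neg C,\,B\wedge\Box C)$, and
\eqref{eq:short} by taking $(A,B,\bot,\bot)$.

\subsection{Layered frames}

\begin{definition}\label{def:layered}
A \emph{layered frame} is a finite nonempty set $W$ with a preorder $\le$, an
irreflexive relation $\prec$ and a relation $R$ such that
\begin{enumerate}
\item $xRy$ implies $x\prec y$, and $x\prec y$ implies $x\le y$;
\item $x\prec y\le z$ implies $x\prec z$;
\item $x\prec yRz$ implies $xRz$.
\end{enumerate}
We define $uS_xv$ to hold iff $xRu$, $xRv$ and $u\le v$.
\end{definition}

The relations $\prec$ and $R$ are transitive, and $\langle W,R,S\rangle$ is a
Veltman frame. If $R$ equals $\prec$, then $\mathsf P$ is valid by the second
condition. Deriving all $S_x$ from one preorder is the idea of Visser's simplified
semantics \cite{Vis88}.

One may think of $x\prec y$ as saying that $y$ is a model of a fixed finite theory
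inside $x$, and of $xRy$ as saying that $y$ also satisfies the further axioms that
$x$ has enumerated. The third condition says that later worlds have enumerated more.

\subsection{Modal completeness}

We argue by elimination of types. Fix a formula $\varphi$, written without $\Box$,
and let $\Delta$ be the set of its subformulas of the form $A\rhd B$. A \emph{type}
assigns truth values to the variables of $\varphi$ and the members of $\Delta$. It
thereby evaluates their Boolean combinations, and $[A]$ denotes the set of types
that make $A$ true. Let $\hat t$ be the conjunction of literals that describes the
type $t$. For a set $Y$ of types let $\widehat Y:=\bigvee_{t\in Y}\hat t$.

Call $Y$ \emph{$t$-closed} if, for each $C\rhd D\in\Delta$ that is true in $t$,
$Y\cap[C]\ne\emptyset$ implies $Y\cap[D]\neq\emptyset$. Unions of $t$-closed sets
are $t$-closed.

\begin{definition}
A \emph{stack} is a sequence
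$c=\langle(t_1,A_1\rhd B_1),\dots,(t_n,A_n\rhd B_n)\rangle$, with $n\ge0$, in which
the $A_i\rhd B_i$ are distinct members of $\Delta$ and $A_i\rhd B_i$ is false in the
type $t_i$. We define sets of types $K_0(c)\supseteq\dots\supseteq K_n(c)$ by
recursion, treating longer stacks first.
\begin{itemize}
\item $t\in K_0(c)$ iff for every $A\rhd B\in\Delta$ that is false in $t$, the
formula $A\rhd B$ is not among the $A_i\rhd B_i$, and the stack
$d=c^\frown(t,A\rhd B)$ satisfies $K_{n+1}(d)\cap[A]\ne\emptyset$.
\item For $1\le i\le n$, $K_i(c)$ is the largest $t_i$-closed subset of
$K_{i-1}(c)\setminus[B_i]$.
\end{itemize}
\end{definition}

Stacks are ordered by the initial segment relation $\sqsubseteq$, and $|c|$ is the
length of $c$.

\begin{lemma}\label{lem:model}
If $t\in K_0(\langle\rangle)$, then $\hat t$ holds at some world of a layered model.
\end{lemma}

\begin{proof}
The worlds are the pairs $(c,t)$ with $c$ a stack and $t\in K_0(c)$. For $x=(c,t)$
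and $u=(d,s)$, with $i=|c|+1$, put
\begin{itemize}
\item $x\le u$ iff $c\sqsubseteq d$;
\item $x\prec u$ iff $c\sqsubset d$ and the $i$-th entry of $d$ has type $t$;
\item $xRu$ iff $x\prec u$ and $s\in K_i(d)$.
\end{itemize}
This is a layered frame. The third condition holds because $K_i(d)$ decreases with
$i$. Let $(c,t)$ force the variables that are true in $t$. We show by induction that
$x=(c,t)$ forces a subformula of $\varphi$ iff it is true in $t$. Only $A\rhd B$
needs attention. Again let $i=|c|+1$.

Suppose that $A\rhd B$ is true in $t$ and that $xRu=(d,s)$ with $s\in[A]$. The set
$K_i(d)$ is $t$-closed and contains $s$, so it contains some $s'\in[B]$. Then
$uS_x(d,s')$.

Suppose that $A\rhd B$ is false in $t$. Let $d=c^\frown(t,A\rhd B)$ and pick
$s\in K_i(d)\cap[A]$. Then $xR(d,s)$. If $(d,s)S_x(d',s')$, then $d\sqsubseteq d'$
and $s'\in K_i(d')$, so $s'\notin[B]$.
\end{proof}

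\begin{lemma}\label{lem:refute}
If $t\notin K_0(\langle\rangle)$, then $\ilx\vdash\neg\hat t$.
\end{lemma}

\begin{proof}
We first show that, for any stack $d$ with $i$-th entry $(t_i,A_i\rhd B_i)$,
\begin{equation}\label{eq:elim}
\il\vdash\hat t_i\to\neg\widehat K_i(d)\rhd\neg\widehat K_{i-1}(d)\vee B_i.
\end{equation}
Start from $Y=K_{i-1}(d)\setminus[B_i]$. As long as some $C\rhd D$ true in $t_i$
has $Y\cap[C]\ne\emptyset$ and $Y\cap[D]=\emptyset$, replace $Y$ by
$Y'=Y\setminus[C]$. No member of $K_i(d)$ is ever removed, so the process ends with
$K_i(d)$. At each step $\neg\widehat{Y'}\to\neg\widehat Y\vee C$ and
$D\to\neg\widehat Y$ are tautologies. Hence \il\ proves
$\hat t_i\to\neg\widehat{Y'}\rhd\neg\widehat Y$, and \eqref{eq:elim} follows by $\mathsf{J2}$.

Say that a stack $c$ of length $n\geq1$, with last entry $(t_n,A_n\rhd B_n)$,
\emph{fails} if $K_n(c)\cap[A_n]=\emptyset$. By assumption some stack
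$o=\langle(t,A\rhd B)\rangle$ fails. Let $\tr$ be the tree of those stacks
$c\sqsupseteq o$ all of whose nonempty initial segments fail. For $c\in\tr$ as above,
substitute in Definition~\ref{def:X}
\[
A_c:=A_n,\qquad B_c:=B_n,\qquad E_c^i:=\neg\widehat K_i(c)\quad(1\le i<n).
\]
Since $c$ fails, $E^i_c\to\neg\widehat K_i(c)$ is a tautology for all $1\le i\le n$.

Suppose that $n\ge2$. All $d\sqsupseteq c$ have the same $n$-th entry, so
\eqref{eq:elim} gives $\il\vdash\hat t_n\to H_c$. As $A_n\rhd B_n$ is false in $t_n$,
\begin{equation}\label{eq:child}
\il\vdash\hat t_n\to\neg X_c.
\end{equation}

Next let $d\in\tr$ and $s\notin K_0(d)$. There are two possible reasons. The first is
that $A_b\rhd B_b$ is false in $s$ for some node $b\sqsubseteq d$, in which case
$\il\vdash\hat s\to\Diamond A_b$. The second is that some $e=d^\frown(s,C\rhd D)$
fails. Then $e$ is a child of $d$, and $\il\vdash\hat s\to\neg X_e$ by
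\eqref{eq:child}. Therefore $\il\vdash\neg\widehat K_0(d)\to E^0_d$.

Together with \eqref{eq:elim} for $i=1$, this gives $\il\vdash\hat t\to H_o$, and so
$\il\vdash\hat t\to\neg X_o$. But $X_o$ is an instance of $\XT$.
\end{proof}

\begin{theorem}\label{thm:modal}
If $\varphi$ is valid on all layered frames, then $\ilx\vdash\varphi$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:model} no type that falsifies $\varphi$ is in $K_0(\langle\rangle)$.
By Lemma~\ref{lem:refute}, \ilx\ refutes all these types.
\end{proof}

\section{Frame conditions and incompleteness of \gj}\label{sec:frames}

For a sequence $\vec x=(x_1,\dots,x_k)$ in a Veltman frame, write $z\rs_{\vec x}v$ if
there is a \emph{path}
\[
z=w_k\,S_{x_k}\,w_{k-1}\,S_{x_{k-1}}\cdots w_1\,S_{x_1}\,w_0=v.
\]

\begin{definition}
Every sequence of length one is a \emph{chain}. If $\vec x$ is a chain and
$z\rs_{\vec x}v$ for some $z$, then $(\vec x,v)$ is a chain. Write $z<_{\vec x}u$ if
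$z\rs_{\vec x}vRu$ for some $v$. We consider the following conditions.
\begin{itemize}
\item[(C)] If $\vec x$ is a chain with last element $x$, then $z<_{\vec x}u$ implies $zS_xu$.
\item[(N$_k$)] If $\vec x$ is a chain of length at most $k$, then $<_{\vec x}$ is
conversely well-founded.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:frames}
A Veltman frame with {\rm(C)} and {\rm(N$_k$)} validates $\XT$ for all $\tr$ of height
at most $k$. A Veltman frame that validates \ilx\ satisfies {\rm(C)} and all {\rm(N$_k$)}.
\end{lemma}

\begin{proof}
Assume (C) and (N$_k$), and suppose that $X_o$ is false at $x_1$ in some model. We
construct a branch $o=c_1,c_2,\dots$ of $\tr$, a chain $x_1,x_2,\dots$ and points
$z_1,z_2,\dots$ such that $X_{c_l}$ is false at $x_l$ and
$z_l\rs_{(x_1,\dots,x_l)}x_{l+1}$. The construction never stops, which is absurd.

Let $c_l$ and $x_l$ be given. Call $u$ \emph{$l$-critical} if $x_lRu$ and no
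$S_{x_l}$-successor of $u$ forces $B_{c_l}$. This property passes to
$S_{x_l}$-successors. Some $l$-critical point forces $A_{c_l}$, and we let $z_l$ be
$<_{(x_1,\dots,x_l)}$-maximal among these points.

Put $w_l=z_l$. Suppose that $1\le i\le l$ and $z_iS_{x_i}w_i\Vdash E^i_{c_l}$. Since
$x_i\Vdash H_{c_i}$ and $w_i$ is $i$-critical, there is $w_{i-1}$ with
$w_iS_{x_i}w_{i-1}\Vdash E_{c_l}^{i-1}$. If $i>1$, then
$z_{i-1}\rs_{(x_1,\dots,x_{i-1})}x_iRw_{i-1}$, so $z_{i-1}S_{x_{i-1}}w_{i-1}$ by (C),
and we can continue. We arrive at $x_{l+1}:=w_0\Vdash E^0_{c_l}$, with
$z_i\rs_{(x_1,\dots,x_i)}w_0$ for every $i\le l$.

If $w_0Ru\Vdash A_{c_i}$ for some $i\le l$, then $z_i<_{(x_1,\dots,x_i)}u$. By (C) the
point $u$ is $i$-critical, contrary to the choice of $z_i$. So $w_0$ forces
$\neg X_e$ for a child $e$ of $c_l$, and we put $c_{l+1}=e$.

For the second statement, suppose that a chain $\vec x=(x_1,\dots,x_k)$ violates one
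of the conditions. Let $\tr$ be the linear tree $c_1\sqsubset\dots\sqsubset c_k$. For
$l<k$ fix a path along $(x_1,\dots,x_l)$ that ends in $x_{l+1}$. Make $E^i_{c_l}$ true
only at its point $w_i$, for $1\le i\le l$, and make $B_{c_l}$ true nowhere. For $c_k$
there are two cases.
\begin{itemize}
\item If $z\rs_{\vec x}vRu$ but not $zS_{x_k}u$, fix a path from $z$ to $v$. Make
$A_{c_k}$ true on $\{z,u\}$ and $B_{c_k}$ on $\{u\}$.
\item If $Z\neq\emptyset$ has no $<_{\vec x}$-maximal element, fix for each $z\in Z$ a
path from $z$ to a point with an $R$-successor in $Z$. Make $A_{c_k}$ true on $Z$ and
$B_{c_k}$ nowhere.
\end{itemize}
In both cases make $E^i_{c_k}$, for $1\le i<k$, true at the points $w_i$ of these paths.
For $l\ge2$ the paths show that $X_{c_l}$ is false at $x_l$. Hence the end of each path
chosen for a node $c$ forces $E_c^0$. So $X_{c_1}$ is false at $x_1$ as well.
\end{proof}

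\begin{lemma}\label{lem:gj}
A Veltman frame with {\rm(C)} and {\rm(N$_1$)} validates \gj.
\end{lemma}

\begin{proof}
The principle $\mathsf W$ is valid by Lemma~\ref{lem:frames}. The broad conditions are
instances of (C), because an $R$-increasing sequence is a chain and $y_0S_{x_0}y_0$.

For the slim conditions, note that if $\vec x=(x_1,\dots,x_k)$ is a chain and $x_kRv$,
then $x_iRv$ for all $i$, by repeated use of (C). We show by induction on $n$ that
$y\rs_{\vec x}z$ implies $\mathcal G_n(x_k,y,z)$. If $zRu$, then $yS_{x_k}u$ by (C). If
also $uS_{x_k}v$, then $uS_zuS_{x_k}vS_{x_{k-1}}v\cdots S_{x_1}v$ is a path along the
chain $(\vec x,z)$, so the induction hypothesis applies to $(z,u,v)$. Finally,
$wRxRyS_wz$ gives $y\rs_{(w,x)}z$.
\end{proof}

\begin{theorem}\label{thm:nonfinite}
The logic \ilx\ cannot be axiomatized by adding finitely many schemes to \il\ or to \gj.
Moreover, \gj\ does not prove \eqref{eq:short}.
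\end{theorem}

\begin{proof}
For $n\ge2$ let $F_n$ have worlds $x_1,\dots,x_n,y_0,\dots,y_n$. The relation $R$ is
given by
\[
x_iRx_j\ \ (i<j),\qquad x_iRy_j\ \ (j\ge i-1),\qquad y_0Ry_n.
\]
Let $S_{y_0}=\{(y_n,y_n)\}$. Let $S_{x_i}$ be the preorder on the $R$-successors of
$x_i$ generated by $R$ and the pairs $(y_i,y_{i-1})$ and $(y_{i-1},y_n)$.

An $S$-step into $x_j$ starts at some $x_l$ with $l\le j$. Consequently, a chain that
ends in $x_i$ consists of points $x_j$ with $j\le i$. Also, $S_{x_i}$ leads from $y_l$
only to $y_l$ itself when $l>i$.

To check (C), let $z\rs vRu$ along a chain with last element $w$. The point $v$ is
$y_0$ or some $x_j$. If $z=x_l$, then in either case $zRu$, so $zS_wu$. If $z=y_l$, then
$v=y_0$ and $u=y_n$, and we may assume that $l<n$. Then $w=x_i$ with $l\ge i-1$. As $y_l$
leads to $y_0$ along the chain, we also have $l\le i$. Hence $y_lS_{x_i}y_n$.

This analysis shows too that a $<_{\vec x}$-cycle requires $y_n\rs_{\vec x}y_0$. One
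$S$-step lowers the index of a $y$ by at most one, so (N$_{n-1}$) holds. But
$y_n<_{(x_1,\dots,x_n)}y_n$, so (N$_n$) fails.

Thus $F_n$ validates \gj\ and all $\XT$ of height below $n$, but not \ilx. Finitely many
schemes of \ilx\ follow from finitely many $\XT$, so they are valid on $F_n$ for large
$n$. This proves the first statement. For the second, make $A$ true only at $y_1$ and $B$
only at $y_2$ in $F_2$. Then \eqref{eq:short} is false at $x_1$.
\end{proof}

\section{Arithmetical soundness of \ilx}\label{sec:sound}

Fix a reasonable theory $T$ and drop the subscript $T$. Let $\ax$ be a single axiom for
\sot, including the axioms of identity and the statement that the operations are total
functions. A \emph{cut} is a formula $J$ that $T$-provably defines a nonempty initial
segment closed under successor, $+$, $\times$ and $\omega_1$. A superscript $J$ denotes
relativization to $J$.

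We use without comment that \sot\ verifies $\mathsf{J1}$--$\mathsf{J3}$ for all sentences,
that translations compose, and that a proof of $\chi$ from $\ax$ translates into a proof
of $\ax^m\to\chi^m$. The following facts are known.

\begin{lemma}\label{lem:tools}
Let $\rho(x)$ be an $\exists\Sigma^b_1$ formula and $\sigma$ an $\exists\Sigma^b_1$
sentence. Then \sot\ proves the following for all sentences $\alpha$, translations $m$
and cuts $J$.
\begin{itemize}
\item[\rm(a)] $\Box\ax^J$, and $\forall x\,\bigl(\rho(x)\to\Box(J(\dot x)\wedge\rho^J(\dot x))\bigr)$.
\item[\rm(b)] $\Diamond^J\alpha\rhd\alpha$.
\item[\rm(c)] There is a cut $I$ with $\Box(\ax^m\wedge\sigma^I\to\sigma^m)$.
\item[\rm(d)] $\alpha\rhd\alpha\wedge\Box^J\neg\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) is the ``outside big, inside small'' principle and (b) is the Henkin construction
on a cut; see \cite[Section~2]{GJ20} and \cite{Vis91}. Item (c) is Pudl\'ak's lemma
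\cite{Pud}, as formalized in \cite{Joo}, for the interpretation $m$ of \sot\ in $T+\ax^m$.
That lemma gives a cut $I'$ of $T+\ax^m$, and we take $\ax^m\to I'(x)$ for $I(x)$.

For (d), note that being a cut is an $\exists\Sigma_1^b$ property. So by (a), $T$ proves
that $\ax$ and the statement that $J$ is a cut both hold in $J$. Relativizing (a) to $J$,
we find that $T$ proves $\Box^J\psi\to\Box^J\Box^J\psi$. The other two derivability
conditions for $\Box^J$ follow directly from (a). L\"ob's argument now shows that $T$ proves
$\Diamond^J\alpha\to\Diamond^J(\alpha\wedge\Box^J\neg\alpha)$. So, provably in $T$,
$\alpha$ implies $(\alpha\wedge\Box^J\neg\alpha)\vee\Diamond^J(\alpha\wedge\Box^J\neg\alpha)$.
Apply (b) and $\mathsf{J1}$--$\mathsf{J3}$.
\end{proof}

The statement $\alpha\rhd\beta$ need not persist under a box. We shall carry along the
weaker statement
\[
\alpha\wk\beta\ :=\ \exists m\,\Box\bigl(\alpha\to(\ax\wedge\beta)^m\bigr),
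\]
which says that $T+\alpha$ interprets the finite theory $\sot+\beta$. It is
$\exists\Sigma^b_1$, so Lemma~\ref{lem:tools} applies to it. Keeping an $\exists\Sigma^b_1$
trace of an interpretation is also the idea behind the approximating theories of \cite{JMV}.

\begin{theorem}[Soundness of \ilx]\label{thm:sound}
If $\ilx\vdash\varphi$, then $\sot\vdash\varphi^*$ for every realization $*$ over $T$.
\end{theorem}

\begin{proof}
It suffices to treat $\XT$. We identify the formulas of Definition~\ref{def:X} with their
realizations. By induction from the leaves we prove, for each node $c$ with $|c|=n$,
\begin{equation}\label{eq:claim}
\sot\vdash\bigwedge_{b\sqsubset c}\Box\neg A_b\ \wedge
\bigwedge_{d\sqsupseteq c}(E_d^{n-1}\wk E^0_d)\ \to\ X_c.
\end{equation}
For $c=o$ the antecedent is provable, by the identity translation, so the theorem follows.

Consider the $\exists\Sigma^b_1$ sentence
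\[
\sigma:=\bigwedge_{b\sqsubseteq c}\Box\neg A_b\ \wedge\bigwedge_{d\sqsupset c}(E_d^{n}\wk E^0_d).
\]
By the induction hypothesis, $\sigma$ implies $X_e$ for every child $e$ of $c$. Hence
\begin{equation}\label{eq:sigma}
\sot\vdash\sigma\to\neg E_c^0.
\end{equation}

Now reason in \sot, and assume $H_c$ and the antecedent of \eqref{eq:claim}. For each
$d\sqsupseteq c$ choose $j_d$ and $k_d$ with
\[
j_d:E^n_d\rhd E_d^{n-1}\vee B_c\qquad\text{and}\qquad
\Box\bigl(E_d^{n-1}\to(\ax\wedge E^0_d)^{k_d}\bigr).
\]
Put $\beta:=\bigvee_{d\sqsupseteq c}\bigl(E^n_d\wedge (B_c)^{j_d}\bigr)$. Since
$j_d:E_d^n\wedge(B_c)^{j_d}\rhd B_c$, we have $\beta\rhd B_c$ by $\mathsf{J3}$.

The theory $T+(E_d^{n-1}\vee B_c)$ proves $(\ax\wedge E_d^0)^{k_d}\vee B_c$, so $T+E^n_d$
proves the $j_d$-translation of this sentence. Writing $m_d$ for the composite of $k_d$
and $j_d$, we obtain
\begin{equation}\label{eq:comp}
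\Box\bigl(E_d^n\wedge\neg\beta\to(\ax\wedge E^0_d)^{m_d}\bigr)\qquad(d\sqsupseteq c).
\end{equation}

Put $\gamma:=A_c\vee\beta$. Let $\rho(x)$ be the $\exists\Sigma^b_1$ formula saying that
$x$ is a sentence and
\[
\Box(A_c\to x)\ \wedge\bigwedge_{b\sqsubset c}\Box\neg A_b\ \wedge
\bigwedge_{d\sqsupset c}(E_d^n\wedge\neg x\wk E_d^0).
\]
Then $\rho(\gamma)$ holds, by \eqref{eq:comp} and our assumptions. Moreover,
$\forall x\,(\rho(x)\wedge\Box\neg x\to\sigma)$ is a theorem of \sot.

Let $I$ be the cut that Lemma~\ref{lem:tools}(c) provides for $m_c$ and $\sigma$. By
Lemma~\ref{lem:tools}(a), $T$ proves that $\ax$ and $\rho(\gamma)$ hold in $I$. Therefore
$\Box(\Box^I\neg\gamma\to\sigma^I)$. By the choice of $I$ and the $m_c$-translation of
\eqref{eq:sigma},
\[
\Box\bigl(\Box^I\neg\gamma\to\neg(\ax\wedge E_c^0)^{m_c}\bigr).
\]
Combining this with \eqref{eq:comp} for $d=c$, where $E^n_c=A_c$, we get
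$\Box(\gamma\wedge\Box^I\neg\gamma\to\beta)$. So, with Lemma~\ref{lem:tools}(d) for the
second step,
\[
A_c\ \rhd\ \gamma\ \rhd\ \gamma\wedge\Box^I\neg\gamma\ \rhd\ \beta\ \rhd\ B_c.
\]
Thus $A_c\rhd B_c$, as required.
\end{proof}

\section{Arithmetical completeness of \ilx}\label{sec:complete}

Theorem~\ref{thm:visser} can realize the relation $\prec$ of a layered frame. We cut
$\prec$ down to $R$ by letting the theory acquire new axioms at nonstandard stages. The
device of changing a presentation while keeping the theorems goes back to Feferman \cite{Fef}.

\begin{lemma}\label{lem:arith}
Let $V$ be as in Theorem~\ref{thm:visser}, and let $\varphi$ be false at some world of a
layered model. Then there are a theory $T$ with the same theorems as $V$ and a realization
$*$ over $T$ such that $T\nvdash\varphi^*$. The sentences $p^*$ are Boolean combinations of
$\Sigma_1$ sentences, and $T$ and $*$ are computable from $V$, $\varphi$ and the model.
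\end{lemma}

\begin{proof}
Let the model be $M=\langle W,\le,\prec,R,\Vdash\rangle$, and write $\varphi$ without $\Box$.
Let $x\preceq y$ mean that $x\prec y$ or $x=y$. This is a partial order.

We first build a model $N$ of \ext{P}. Add to $W$ a point $y'$ for each $y\in W$. For
$x\in W$ put $x\prec y'$ iff $x\preceq y$, and $x\le y'$ iff $x\le y$. Add also a root
$w_0$ that is $\prec$-below and $\le$-below all other points, and close $\le$ under
reflexivity. With $\prec$ in the role of $R$ this is a layered frame, and it validates
$\mathsf P$. For $x\in W$ take variables $q_x$ and $r_x$, and in $N$ put
\[
u\Vdash q_x\iff x\prec u,\qquad u\Vdash r_x\iff xRu,
\]
where $R$ is the relation of $M$. For $Y\subseteq W$ let
\[
\chi_Y:=\bigwedge_{x\in Y}\Box q_x\wedge\bigwedge_{x\in W\setminus Y}\neg\Box q_x,
\qquad\theta_Y:=\bigwedge_{x\in Y}r_x.
\]
For $x,y\in W$ we have $N,y\Vdash\Box q_x$ iff $x\preceq y$, as one sees by considering $y'$.
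So $y$ forces $\chi_Y$ just for $Y={\downarrow}y:=\{x\in W\mid x\preceq y\}$. By the third
condition of Definition~\ref{def:layered}, $\theta_{{\downarrow}y}$ holds at $u$ iff $yRu$.

Define a translation $\circ$ that commutes with the connectives by
\[
p^\circ:=\bigvee_{M,y\Vdash p}\chi_{{\downarrow}y},\qquad
(A\rhd B)^\circ:=\bigvee_{Y\subseteq W}\bigl(\chi_Y\wedge
(\theta_Y\wedge A^\circ\rhd\theta_Y\wedge B^\circ)\bigr).
\]
By induction on $A$, the preceding remarks give $N,y\Vdash A^\circ$ iff $M,y\Vdash A$, for
all $y\in W$. Since also $N,x\nVdash q_x$, the formula
$\Box\varphi^\circ\vee\bigvee_{x\in W}\Box q_x$ is false at $w_0$. So it is not provable in
\ext{P}. Theorem~\ref{thm:visser} yields a realization $\sharp$ over $V$ such that $V$ does
not prove its image. In particular,
\[
V\nvdash(\varphi^\circ)^\sharp\qquad\text{and}\qquad V\nvdash q_x^\sharp\quad(x\in W).
\]

Let $T$ consist of the axioms of $V$ and the sentences
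\[
\mathsf{Proof}_V(\overline k,\ulcorner q_x^\sharp\urcorner)\to r_x^\sharp
\qquad(x\in W,\ k\in\omega),
\]
with efficient numerals $\overline k$. This set is recognizable in polynomial time. All the
antecedents are false and hence refutable in $V$, so $T$ and $V$ have the same theorems.

Now reason in \isig. There is exactly one $Y$ for which $\chi_Y^\sharp$ holds. If $x\notin Y$,
then $V$ refutes the antecedents of all new axioms for $x$. If $x\in Y$, then $V$ proves one
of these antecedents. Using $\Sigma_1$-collection, we see that $T$ has the same theorems as
$V+\theta_Y^\sharp$. Hence, for all $\alpha$ and $\beta$,
\[
\alpha\rhd_T\beta\ \leftrightarrow\ \theta_Y^\sharp\wedge\alpha\rhd_V\theta_Y^\sharp\wedge\beta.
\]

Put $p^*:=(p^\circ)^\sharp$. By induction on $A$ it follows that
$\isig\vdash A^*\leftrightarrow(A^\circ)^\sharp$, where the left side is read over $T$ and the
right side over $V$. Therefore $T\nvdash\varphi^*$. The remaining statements are clear from
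the construction and the remark after Theorem~\ref{thm:visser}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
For every formula $\varphi$ the following are equivalent.
\begin{enumerate}
\item $\ilx\vdash\varphi$.
\item $\varphi\in\ilal$.
\item $\varphi$ is valid on all layered frames.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement implies the second by Theorem~\ref{thm:sound}. The second implies the
third by Lemma~\ref{lem:arith}, with a finite axiomatization of \isig\ for $V$. The third
implies the first by Theorem~\ref{thm:modal}.
\end{proof}

\begin{corollary}\label{cor:pspace}
The logic \ilal\ is PSPACE-complete. It is not finitely axiomatizable, even over \gj.
\end{corollary}

\begin{proof}
The second statement is Theorem~\ref{thm:nonfinite}. By Lemmas~\ref{lem:model} and
\ref{lem:refute} and Theorem~\ref{thm:main}, $\varphi\in\ilal$ iff
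$K_0(\langle\rangle)\subseteq[\varphi]$. To test whether $t\in K_0(c)$, we run the elimination
from the proof of Lemma~\ref{lem:refute} on each stack $d=c^\frown(t,A\rhd B)$. Every set that
occurs is $K_0(d)$ minus a union of sets $[C]$, with $C$ a subformula of $\varphi$, so we store
only these $C$. Whether such a set meets a given $[D]$ is decided by running through all types
and calling the test for $K_0(d)$. The recursion has depth at most $|\Delta|+1$, so polynomial
space suffices.

For hardness, the $\rhd$-free fragment of \ilal\ is $\mathbf{GL}$ by Solovay's theorem
\cite{Sol}, and $\mathbf{GL}$ is PSPACE-complete \cite{CZ}.
\end{proof}

Finally we show that the intersection defining \ilal\ is attained, and at every strength.
The argument uses the recursion theorem in the manner familiar from uniform versions of
Solovay's theorem.

\begin{theorem}\label{thm:single}
Let $U$ be a sound theory that proves \isig. There are a theory $T$ with exactly the same
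axioms as $U$ and a realization $\natural$ over $T$ such that, for all $\varphi$,
\[
T\vdash\varphi^\natural\iff\varphi\in\ilal.
\]
In particular, $\il(T)=\ilal$.
\end{theorem}

\begin{proof}
Let $V_m$ be the finite list of axioms of $U$ of length at most $m$. Fix $m_0$ with
$V_{m_0}\vdash\isig$. We describe a Turing machine that has access to its own index. It begins
with a \emph{search phase}, and if it ever halts, its output is a pair $(T',*)$ as in
Lemma~\ref{lem:arith}. From the index we define $T$ and $\natural$ as follows.
\begin{itemize}
\item An axiom $a$ of $U$ is an axiom of $T$ if the search phase lasts at least as many steps as
$a$ has symbols. Further, if $w$ is a halting computation of the machine with output $(T',*)$,
then $a\wedge\overline w=\overline w$ is an axiom of $T$ for each axiom $a$ of $T'$.
\item The sentence $p^\natural$ says that the machine halts with an output $(T',*)$ for which
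$p^*$ is true. Here we use a truth definition for Boolean combinations of $\Sigma_1$ sentences,
which is available in \isig.
\end{itemize}
The theory $T'$ is specified by a finite list of axioms and of schemes of the form used in
Lemma~\ref{lem:arith}. So the axioms of $T$ are recognizable in polynomial time.

In its search phase the machine looks for a formula $\varphi\notin\ilal$ and a $U$-proof of
$\varphi^\natural$, read over $T$. This is possible by Corollary~\ref{cor:pspace}. If it finds
them, it ends the phase at a step $m\ge m_0$ that exceeds the length of the proof. It then finds
a layered countermodel to $\varphi$, computes the pair $(T',*)$ of Lemma~\ref{lem:arith} for
$V_m$, and halts.

Suppose that this happens. Then $V_m\vdash\varphi^\natural$. The theory \isig\ verifies the
computation. So it proves that $T$ and $T'$ have the same theorems, and that
$p^\natural\leftrightarrow p^*$ for each variable $p$ of $\varphi$. Hence it proves that
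$\varphi^\natural$ over $T$ is equivalent to $\varphi^*$ over $T'$. Thus $V_m\vdash\varphi^*$,
contrary to Lemma~\ref{lem:arith}.

So the search never ends. It follows that $T$ has exactly the axioms of $U$, and that
$T\nvdash\varphi^\natural$ whenever $\varphi\notin\ilal$. The other direction holds because $T$
is reasonable.
\end{proof}

For Peano Arithmetic this does not conflict with the theorem of Berarducci and Shavrukov. Their
theorem concerns presentations for which essential reflexivity is verifiable in the theory itself.

\end{document}
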